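# Sharp stability for Barthe's reverse Brascamp–Lieb inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every reverse Brascamp–Lieb inequality that has an extremizer is stable in $L^1$ with the optimal exponent $1/2$, for arbitrary measurable functions. When all extremizers are Gaussian, the constant depends only on an explicit spectral gap, and not on the dimension. We also answer Barthe's question by showing that a Gaussian extremizer exists whenever any extremizer does, and we prove a uniform stability conjecture of Böröczky, Fodor and Hug.

## 1. Introduction

Let $B_i:\mathbb R^n\to\mathbb R^{n_i}$ be linear surjections and $c_i>0$, for $i=1,\dots,k$. For Borel functions $f_i\ge0$ put

$$Sf(x)=\sup\Big\{\prod_i f_i(x_i)^{c_i}:\ x=\sum_i c_iB_i^*x_i\Big\}.$$

Barthe [4] proved that the best constant $D$ in

$$\int Sf\ \ge\ D\prod_i\Big(\int f_i\Big)^{c_i}\tag{1}$$

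can be computed by testing Gaussians. We always assume $D>0$. For a tuple $f$ of probability densities, the *deficit* is

$$\delta(f)=\log\Big(D^{-1}\int Sf\Big),$$

and $f$ is an *extremizer* if $\delta(f)=0$. Lebesgue measurable functions and inner integrals are covered by passing to Borel minorants.

The datum is *geometric* if the $B_i$ are orthogonal projections $P_i$ onto subspaces $E_i\subset\mathbb R^n$ with $\sum c_iP_i=I$. Then $D=1$. The *independent subspaces* $F_1,\dots,F_\ell$ are the nonzero intersections $\bigcap_iE_i'$ with $E_i'\in\{E_i,E_i^\perp\}$. Let $F_0$ be the orthogonal complement of their sum. Let $\mathcal E$ consist of the tuples that have, after a translation of each entry, the form

$$g_i(x)=\gamma_i(P_{F_0}x)\prod_{j\ge1:\,F_j\subset E_i}\psi_j(P_{F_j}x).$$

Here $\gamma_i$ is the Gaussian density on $E_i\cap F_0$ with covariance $\Sigma|_{E_i\cap F_0}$, where $\Sigma>0$ commutes with every $P_i$. Each $\psi_j$ is a probability density on $F_j$, and it is log-concave if $F_j\subset E_i$ for at least two indices $i$.

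### Previous results

Böröczky, Kalantzopoulos and Xi [9] proved that the extremizers of a geometric datum are, up to null sets, the members of $\mathcal E$. Barthe [4] asked whether (1) can have an extremizer without having a Gaussian one. This is listed as open in [9] and in the survey [7].

Sharp stability in (1) was known for the Prékopa–Leindler inequality, which is the case $E_i=\mathbb R^n$. It is due to Figalli, van Hintum and Tiba [14]; see also [19]. For the *forward* Brascamp–Lieb inequality, Ammari [1] recently proved sharp stability for extremizable data, after partial results of Bennett and Christ [6]; see also [22]. He names the reverse inequality as a more ambitious open direction, and notes that his constants are not uniform in the datum.

### New results

**Theorem 1 (sharp stability).** *Suppose that (1) has an extremizer. There is a constant $C$, depending only on the datum, such that for every tuple $f$ of probability densities some extremizer $g$ satisfies*

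$$\sum_i\|f_i-g_i\|_1\le C\sqrt{\delta(f)}.$$

*If $\delta(f)\le1$, then also $\|Sf-Sg\|_1\le C\sqrt{\delta(f)}$. For geometric data one can take $g\in\mathcal E$. The exponent $1/2$ is optimal unless all $c_i=1$, in which case every tuple is an extremizer.*

**Theorem 2 (Barthe's question).** *If (1) has an extremizer, then it has a Gaussian extremizer, and linear changes of variables make the datum geometric. The first assertion holds for all forward-reverse Brascamp–Lieb inequalities.*

Together with [9], Theorem 2 determines the equality cases of (1) for every datum.

For a geometric datum, let $\mathcal A$ be the algebra of matrices commuting with all $P_i$, and let $T_r=\sum_ic_iP_i^{\otimes r}$. We regard $T_2$ as the map $M\mapsto\sum c_iP_iMP_i$ on matrices. Put

$$\kappa=1-\max\big(\|T_2|_{\mathcal A^\perp}\|_{op},\ \|T_3\|_{op}\big).$$

**Theorem 3 (dimension-free stability).** *If a geometric datum has no independent subspace, then $\kappa>0$. There is an absolute constant $C$ such that $\delta(f)<\kappa/16$ implies*

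$$\inf_{g\in\mathcal E}\sum_ic_i\|f_i-g_i\|_1^2\le C\,\frac{\delta(f)}\kappa .$$

Replacing each $E_i$ by $E_i\otimes\mathbb R^d$ does not change $\kappa$. For example, three equiangular lines in the plane with $c_i=2/3$ have $\kappa=1/4$. The corresponding dual of Young's inequality on $\mathbb R^d$ is therefore stable uniformly in $d$.

**Theorem 4 (uniformity in the datum).** *Let $\xi_i$ be unit vectors with $\sum c_i\xi_i\otimes\xi_i=I$. Let $E_i=\mathbb R\xi_i$ and $f_i(s\xi_i)=\varphi(s)$, where $\varphi$ is a probability density on $\mathbb R$. Then, for an absolute constant $c>0$,*

$$\delta(f)\ge c\,\omega\inf_{g\ \mathrm{Gaussian}}\|\varphi-g\|_1^2,\qquad \omega=\sum_{i,j}c_ic_j\langle\xi_i,\xi_j\rangle^2\big(1-\langle\xi_i,\xi_j\rangle^2\big).$$

*If the measure $\mu$ with masses $c_i$ at the points $\xi_i$ is even, then $\omega\ge c(n)\Delta^2$. Here $\Delta$ is the Wasserstein distance $W_1$ from $\mu$ to the nearest measure with masses $1/2$ at $\pm e_1,\dots,\pm e_n$, over all orthonormal bases $(e_a)$.*

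This proves Conjecture 2.2 of Böröczky, Fodor and Hug [8], with exponent $2$. As noted in [1], the conjecture must be read with an infimum over the variance of the Gaussian. For even $\varphi$, centring the Gaussian increases the distance by a factor of at most $3$.

### Method

We couple the densities through projections of one Brownian motion, following Lehec [18]. The deficit then controls a quadratic form in certain Hessian processes, and the Wiener chaos expansion gives this form a spectral gap. The use of such processes for deficit estimates comes from [12, 13]. The independent subspaces need a different argument, which compares triangular transports taken in two opposite orders. Theorem 1 uses the theorem of [14] as an input. We do not treat stability for data without extremizers.

## 2. Preliminaries

In Sections 2–4 the datum is geometric. "Density" means Borel probability density. The only density on $\{0\}$ is $1$. We write $\bar x=\sum c_ix_i$, $\gamma$ for the standard Gaussian, $\mathrm{KL}$ for relative entropy, $\mathsf h$ for differential entropy, $\mathrm{TV}$ for total variation distance, and $\|\cdot\|$ for the Hilbert–Schmidt norm.

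We use two stability theorems.

**(PL)** (Figalli, van Hintum and Tiba [14].) If $f,g$ are densities on $\mathbb R^d$, $h(\lambda x+(1-\lambda)y)\ge f(x)^\lambda g(y)^{1-\lambda}$ for all $x,y$, and $\int h=1+\varepsilon$, then $f$ and a translate of $g$ are within $C(d,\lambda)\sqrt\varepsilon$ in $L^1$ of one log-concave function.

**(LS)** (Dolbeault, Esteban, Figalli, Frank and Loss [11].) There is an absolute constant $\beta>0$ such that every probability measure $\nu=g^2\gamma$ with $0\le g\in H^1(\gamma)$ satisfies

$$4\int|\nabla g|^2d\gamma-2\,\mathrm{KL}(\nu\|\gamma)\ge\beta\inf_{b,c}\int(g-ce^{b\cdot x})^2d\gamma .$$

The infimum equals $\inf_a(1-\alpha_a^2)$, where $\alpha_a$ is the Hellinger affinity of $\nu$ and $N(a,I)$. It is therefore at least $\inf_a\mathrm{TV}(\nu,N(a,I))^2$.

**Symmetries.** Translating the $f_i$ separately preserves $\delta$ and $\mathcal E$. So does pushing all $f_i$ forward by a positive definite $L\in\mathcal A$, because

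$$\sum_ic_i\log\det(L|_{E_i})=\sum_ic_i\operatorname{tr}(P_i\log L)=\log\det L.\tag{2}$$

**Approximation.** It suffices to prove our bounds on the distance to $\mathcal E$, or to the Gaussians, for continuous compactly supported $f_i$. Indeed, Lusin's theorem gives bounded, compactly supported, upper semicontinuous $\varphi_i\le f_i$ arbitrarily close to $f_i$ in $L^1$. These are decreasing limits of continuous functions $\varphi_i^m$ supported in a fixed ball. By compactness, $S\varphi^m\downarrow S\varphi\le Sf$. After normalization, we obtain tuples converging to $f$ in $L^1$ with $\limsup\delta\le\delta(f)$. Equal entries can be kept equal. We assume this regularity of $f$ in Sections 3 and 4.

## 3. The Gaussian part

### 3.1. The Föllmer process

Let $\mu$ have a bounded, compactly supported density on $\mathbb R^d$, and let $W$ be a Brownian motion. Put $\varrho_t(x)=\mathbb E\frac{d\mu}{d\gamma}(x+W_{1-t})$ and define

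$$dX_t=dW_t+u_t\,dt,\quad X_0=0,\qquad u_t=\nabla\log\varrho_t(X_t),\qquad H_t=\nabla^2\log\varrho_t(X_t).$$

The Hessian is bounded for $t\le\tau<1$, so the solution is strong, that is, adapted to $W$. The following facts are standard [12, 17].

* **(F1)** $X_1\sim\mu$, and $X_t$ has density $\varrho_t$ with respect to $N(0,tI)$. Given $X_t$, the path up to time $t$ is a Brownian bridge.
* **(F2)** $du_t=H_t\,dW_t$, and $\mathrm{KL}(X_\tau\|N(0,\tau I))=\frac12\int_0^\tau\mathbb E|u_t|^2dt$ for $\tau\le1$.
* **(F3)** $H_t+u_t\otimes u_t$ is a martingale on $[0,1)$, so $\frac d{dt}\mathbb EH_t=-\mathbb EH_t^2$.
* **(F4)** Every adapted drift $v$ satisfies $\mathrm{KL}(W_1+\int_0^1v_tdt\,\|\,\gamma)\le\frac12\int_0^1\mathbb E|v_t|^2dt$.

**Lemma 5.** *Let $\eta=\int_0^1t(1-t)\mathbb E\|H_t\|^2dt$. Then $\inf_a\mathrm{TV}(\mu,N(a,I))\le C\sqrt\eta$, with $C$ absolute.*

*Proof.* Let $\tau=3/4$ and $\varepsilon_a=\mathrm{TV}(X_\tau,N(\tau a,\tau I))$. By (F1) and (F2), the left side of (LS) for the law of $X_\tau/\sqrt\tau$ equals

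$$\tau\mathbb E|u_\tau|^2-\int_0^\tau\mathbb E|u_t|^2dt=\int_0^\tau t\,\mathbb E\|H_t\|^2dt\le4\eta .$$

Hence $\inf_a\varepsilon_a\le C\sqrt\eta$.

We compare four laws on path space. Let $\mathbb P$ be the law of $X$, and $\mathbb W_a$ the law of Brownian motion with drift $a$. Let $\mathbb Q$ and $\mathbb Q_a$ agree with $\mathbb P$ up to time $1/2$ and then have the constant drifts $u_{1/2}$ and $a$, respectively. Write $\mathrm{TV}_t$ for the distance between restrictions to $[0,t]$.

Girsanov's formula gives

$$\mathrm{KL}(\mathbb P\|\mathbb Q)=\tfrac12\int_{1/2}^1\mathbb E|u_t-u_{1/2}|^2dt=\tfrac12\int_{1/2}^1(1-t)\mathbb E\|H_t\|^2dt\le\eta.$$

So $\mathrm{TV}_1(\mathbb P,\mathbb Q)\le\sqrt\eta$ by Pinsker's inequality. The laws $\mathbb P$ and $\mathbb W_a$ have the same bridges, so $\mathrm{TV}_\tau(\mathbb P,\mathbb W_a)=\varepsilon_a$. Also $\mathrm{TV}_1(\mathbb Q_a,\mathbb W_a)=\mathrm{TV}_{1/2}(\mathbb P,\mathbb W_a)\le\varepsilon_a$. Therefore $\mathrm{TV}_\tau(\mathbb Q,\mathbb Q_a)\le\sqrt\eta+2\varepsilon_a$.

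For $t\ge1/2$ we have

$$\mathrm{TV}_t(\mathbb Q,\mathbb Q_a)=\mathbb E\,\sigma\big(\sqrt{t-1/2}\,|u_{1/2}-a|\big),\qquad \sigma(r)=\mathrm{TV}(N(0,1),N(r,1)).$$

Since $\sigma$ is concave and $\sigma(0)=0$, the value at $t=1$ is at most $\sqrt2$ times the value at $t=\tau$. The triangle inequality now gives $\mathrm{TV}_1(\mathbb P,\mathbb W_a)\le C(\sqrt\eta+\varepsilon_a)$. Pass to the endpoint at time $1$ and take the infimum over $a$. ∎

### 3.2. A lower bound for the deficit

Let $W$ be a Brownian motion in $\mathbb R^n$. Let $X^i,u^i,H^i$ be the processes associated with $f_i$ and driven by $P_iW$. Extend $H^i_t$ by zero on $E_i^\perp$, and put $\bar H_t=\sum c_iH^i_t$.

**Lemma 6.**
$$\delta(f)\ge\frac12\int_0^1t(1-t)\Big(\sum_ic_i\mathbb E\|H^i_t\|^2-\mathbb E\|\bar H_t\|^2\Big)dt.$$

*Proof.* On $\bigoplus E_i$ consider the quadratic form

$$Q(x)=\sum c_i|x_i|^2-|\bar x|^2=\sum c_i|x_i-P_i\bar x|^2 .$$

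It is unchanged when a tuple $(P_ib)_i$ is added to $x$. Hence $Q(X_1)=Q(\int_0^1u_tdt)$. Gibbs' inequality gives

$$\delta(f)\ge\mathsf h(\bar X_1)+\mathbb E\log Sf(\bar X_1)\ge\mathsf h(\bar X_1)-\sum c_i\mathsf h(X^i_1).$$

Since $\sum c_i\dim E_i=n$, the right side equals

$$\sum c_i\mathrm{KL}(X_1^i\|\gamma)-\mathrm{KL}(\bar X_1\|\gamma)-\tfrac12\mathbb EQ(X_1).$$

Now $\bar X_1=W_1+\int_0^1\bar u_tdt$, so (F2) and (F4) yield

$$2\delta(f)\ge\int_0^1\mathbb EQ(u_t)\,dt-\mathbb EQ\Big(\int_0^1u_t\,dt\Big).$$

Let $b(t)$ be the expression in parentheses in the lemma. We have $u^i_t=u^i_0+\int_0^tH^i_sdW_s$ and $\int_0^1u^i_tdt=u^i_0+\int_0^1(1-t)H^i_tdW_t$. By Itô's isometry, the two terms above are $Q(u_0)+\int(1-t)b$ and $Q(u_0)+\int(1-t)^2b$. Both are finite by (F2). Subtracting proves the lemma. ∎

### 3.3. Choosing the covariance

Let $M_t$ be the orthogonal projection of $\mathbb E\bar H_t$ onto $\mathcal A$. Set

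$$R^i_t=H^i_t-M_tP_i,\qquad v(t)=\sum c_i\mathbb E\|R^i_t\|^2,\qquad w(t)=\sum c_i\mathbb E\|H^i_t\|^2.$$

Expanding the squares gives

$$w(t)=\|M_t\|^2+v(t),\qquad \mathbb E\|\bar H_t\|^2=\|M_t\|^2+\mathbb E\|\bar R_t\|^2.\tag{3}$$

**Proposition 7.** *For any geometric datum, we can arrange $M_{1/2}=0$ by pushing $f$ forward by a positive definite element of $\mathcal A$. If then $\theta:=\int_0^1t(1-t)v(t)\,dt<1/8$, we have*

$$\sum_ic_i\inf_{a\in E_i}\|f_i-\gamma(\cdot-a)\|_1^2\le C\theta$$

*with $C$ absolute.*

*Proof.* Let $G$ be an independent standard Gaussian vector. For positive definite $K\in\mathcal A$ define

$$\Phi(K)=\sum c_i\mathsf h(X^i_1+K^{1/2}P_iG)-\tfrac14\log\det K.$$

Since $f_i\le C_f\gamma$, the density of $X^i_1+K^{1/2}P_iG$ is at most $C_f\det((I+K)|_{E_i})^{-1/2}$. By (2),

$$\Phi(K)\ge\tfrac12\log\det(I+K)-\tfrac14\log\det K-C_f'.$$

This tends to $\infty$ if any eigenvalue of $K$ tends to $0$ or $\infty$. So $\Phi$ has a minimizer $K_0$. After pushing $f$ forward by $K_0^{-1/2}$, we may assume $K_0=I$.

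Let $\mathcal I_i$ be the Fisher information matrix of $X^i_1+P_iG$. By de Bruijn's identity, the derivative of $\Phi$ at $I$ in a symmetric direction $A\in\mathcal A$ is $\langle\frac12\sum c_i\mathcal I_i-\frac14I,A\rangle$, and it vanishes. By (F1), $X^i_{1/2}$ has the law of $(X_1^i+P_iG)/2$, and so $\mathbb EH^i_{1/2}=2P_i-4\mathcal I_i$. Since $\mathcal A$ is closed under transposition, it follows that $M_{1/2}=0$.

By (F3) and the inequality $\|H^2\|\le\|H\|^2$, we have $\|M_t'\|\le w(t)$. For $t\le1/2$ put

$$Y(t)=\int_t^{1/2}w(r)\,dr,\qquad \Psi(t)=\int_t^{1/2}r\,w(r)\,dr=tY(t)+\int_t^{1/2}Y(r)\,dr .$$

For $t\le r\le 1/2$ we have $\|M_r\|\le Y(r)$ and $rY(r)\le\Psi(r)\le\Psi(t)$. Thus (3) gives

$$\Psi(t)\le\int_t^{1/2}rY(r)^2dr+2\theta\le\Psi(t)^2+2\theta .$$

As $2\theta<1/4$, the continuous function $\Psi$ never equals $1/2$. Since $\Psi(1/2)=0$, it stays below $1/2$, and hence $\Psi\le4\theta$. The same argument applies on $[1/2,1)$ with $1-t$ in place of $t$. So $\int_0^1t(1-t)w\le8\theta$, and Lemma 5 finishes the proof. ∎

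### 3.4. Proof of Theorem 3

We first show that $\kappa>0$. We have $0\le T_r\le I$ and

$$\|M\|^2-\langle T_2M,M\rangle=\tfrac12\sum c_i\|P_iM-MP_i\|^2.$$

So the fixed space of $T_2$ is exactly $\mathcal A$.

Suppose $T_3\tau=\tau\ne0$, and let $P_i^{(a)}$ denote $P_i$ acting on the $a$-th tensor factor. Since $P_i^{\otimes3}\le P_i^{(a)}$ and $\sum c_iP_i^{(a)}=I$, we get $P_i^{(a)}\tau=P_i^{\otimes3}\tau$ for all $i$ and $a$. Consequently

$$P_i^{(1)}P_j^{(1)}\tau=P_i^{(1)}P_j^{(3)}\tau=P_j^{(3)}P_i^{(2)}\tau=P_i^{(2)}P_j^{(1)}\tau=P_j^{(1)}P_i^{(1)}\tau .$$

View $\tau$ as a linear map from the last two factors to the first. Its range is invariant under each $P_i$, because $P_i^{(1)}\tau=P_i^{(2)}\tau$. The last display shows that the $P_i$ commute on this range. They therefore have a common eigenvector, which lies in an independent subspace. This is a contradiction, so $\kappa>0$.

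On square-integrable matrix-valued functionals of $W$, define the orthogonal projections

$$\Pi_iR=\mathbb E\big[P_iRP_i\mid (P_iW_s)_{s\le1}\big].$$

The $d$-th Wiener chaos component of $R$ is an iterated Itô integral whose kernel takes values in $(\mathbb R^n)^{\otimes(d+2)}$. The projection $\Pi_i$ applies $P_i^{\otimes(d+2)}$ to this kernel. So $\sum c_i\Pi_i$ acts on it as $T_{d+2}$. For $d\ge1$ we have $T_{d+2}\le T_3\otimes I\le(1-\kappa)I$.

Fix $t$ and drop it from the notation. The component of $\bar R$ of order $0$ lies in $\mathcal A^\perp$. Hence $\sum c_i\mathbb E\|\Pi_i\bar R\|^2\le(1-\kappa)\mathbb E\|\bar R\|^2$. Since $\Pi_iR^i=R^i$, the Cauchy–Schwarz inequality gives

$$\mathbb E\|\bar R\|^2=\sum c_i\mathbb E\langle R^i,\Pi_i\bar R\rangle\le\big(v\,(1-\kappa)\,\mathbb E\|\bar R\|^2\big)^{1/2}.$$

Thus $\mathbb E\|\bar R\|^2\le(1-\kappa)v$. By (3) and Lemma 6, $\delta(f)\ge\kappa\theta/2$. Apply this after the normalization of Proposition 7. The assumption $\delta(f)<\kappa/16$ gives $\theta<1/8$, and the proposition yields the theorem. ∎

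### 3.5. Proof of Theorem 4

Apply Proposition 7 to $\varphi$ and the trivial datum $n=k=c_1=1$. After a dilation of $\varphi$, which does not change $\delta(f)$, the scalar Hessian process $H_t$ of $\varphi$ satisfies

$$\inf_g\|\varphi-g\|_1^2\le C\int_0^1t(1-t)\operatorname{Var}(H_t)\,dt.$$

This is trivially true also when the integral is at least $1/8$.

We have $H^i_t=H_t(\langle W,\xi_i\rangle)\,\xi_i\otimes\xi_i$, where $H_t$ is viewed as a functional of its driving path. Let $b_d$ be the squared norm of the $d$-th chaos component of $H_t$, and let $r_{ij}=\langle\xi_i,\xi_j\rangle$. Using $\sum_{i,j} c_ic_jr_{ij}^2=n=\sum_i c_i$, we obtain

$$\sum c_i\mathbb E\|H^i_t\|^2-\mathbb E\|\bar H_t\|^2=\sum_{d\ge1}b_d\sum_{i,j}c_ic_jr_{ij}^2(1-r_{ij}^d)\ge\frac\omega2\operatorname{Var}(H_t),$$

because $1-r^d\ge1-|r|\ge(1-r^2)/2$. Lemma 6 now proves the first assertion.

For the second assertion, constants may depend on $n$. Put $\phi(x,y)=\langle x,y\rangle^2(1-\langle x,y\rangle^2)$. By the Cauchy–Binet formula, $\int\det(v_1,\dots,v_n)^2d\mu^{\otimes n}=n!$. So $\det^2\ge n!/(2n^n)$ on a set of $\mu^{\otimes n}$-measure at least $n!/2$. By averaging, this set contains a tuple with

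$$\sum_{a,b}\phi(v_a,v_b)+\sum_a\int\phi(x,v_a)\,d\mu(x)\le C\omega .$$

For $a\ne b$ we have $1-\langle v_a,v_b\rangle^2\ge\det^2$, and hence $|\langle v_a,v_b\rangle|\le C\sqrt\omega$. So some orthonormal basis satisfies $|e_a-v_a|\le C\sqrt\omega$. The function $\sqrt\phi$ is Lipschitz on pairs of unit vectors, and

$$\sum_a\phi(x,e_a)=1-\sum_a\langle x,e_a\rangle^4\ge\tfrac12\operatorname{dist}(x,\{\pm e_a\}_a)^2.$$

Therefore moving each atom of $\mu$ to a nearest point $\pm e_a$, symmetrically under $x\mapsto -x$, has $W_1$ cost at most $C\sqrt\omega$. Since $\int\langle x,e_a\rangle^2d\mu=1$, the resulting even measure has masses $\frac12+O(\sqrt\omega)$. Thus $\Delta\le C\sqrt\omega$. ∎

## 4. Splitting off an independent subspace

From now on, constants may depend on the datum.

### 4.1. Tools

Given densities $\varphi_i$ on $E_i$, let $\nabla\phi_i$ be the Brenier map from $\gamma$ to $\varphi_i$. Let $G$ be a standard Gaussian vector in $\mathbb R^n$. We call $X_i=\nabla\phi_i(P_iG)$ the *Barthe coupling* of $(\varphi_i)$. For every measurable $h\ge0$ it satisfies

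$$\mathbb E\,\frac{h(\bar X)}{\prod_i\varphi_i(X_i)^{c_i}}\le\int h.\tag{4}$$

This is Barthe's argument [4]. The function $\phi=\sum c_i\phi_i\circ P_i$ is convex, and $\bar X=\nabla\phi(G)$. Combine the almost everywhere Monge–Ampère equation [20] with the inequality $\det\sum c_iA_iP_i\ge\prod(\det A_i)^{c_i}$ for positive definite $A_i$ on $E_i$ [4, 9]. This gives

$$\det\nabla^2\phi(x)\ge\gamma(x)\Big/\prod_i\varphi_i(\nabla\phi_i(P_ix))^{c_i}\quad\text{a.e.}$$

Then (4) follows from the area inequality $\int h(\nabla\phi)\det\nabla^2\phi\le\int h$. When the densities depend measurably on a parameter, the Brenier maps can be chosen jointly measurable [15].

**Lemma 8.** *Let $Q_j$, $j\in J$, be finitely many orthogonal projections whose ranges intersect in $\{0\}$. Let $G,G'$ be independent standard Gaussian vectors. For any Borel maps $s_j$ into a separable pseudometric space, and any $i\in J$,*

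$$\mathbb E\,d\big(s_i(Q_iG),s_i(Q_iG')\big)\le C\max_{j,l}\Big(\mathbb E\,d\big(s_j(Q_jG),s_l(Q_lG)\big)^2\Big)^{1/2},$$

*where $C$ depends only on the projections.*

*Proof.* Call the maximum $\varepsilon$, and put $s=s_i\circ Q_i$. The product of all the $Q_j$ has norm less than $1$. So some product $R=Q_{j_N}\cdots Q_{j_1}$ has norm less than $1/2$.

Let $G_0=G$ and $G_r=Q_{j_r}G_{r-1}+(I-Q_{j_r})G_r'$, with independent standard Gaussians $G_r'$. Each $G_r$ is standard Gaussian, and $Q_{j_r}G_r=Q_{j_r}G_{r-1}$. So $d(s(G_{r-1}),s(G_r))$ has $L^2$ norm at most $2\varepsilon$, and $d(s(G_0),s(G_N))$ has $L^2$ norm at most $2N\varepsilon$.

The Gaussian vector $(G_0,G_N)$ has covariance at least $(1-\|R\|_{op})I>\frac12I$. Its density $\pi$ therefore satisfies $\int(\gamma\otimes\gamma)^2/\pi<\infty$. The Cauchy–Schwarz inequality completes the proof. ∎

We also need three standard facts about log-concave densities. Let $q$ be a centred log-concave density. Constants here depend only on the dimension and on an upper bound for $\operatorname{Cov}q$.

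* **(L1)** $\int|u-\int uq|\,q\le C\int|\nabla u|\,q$ for locally Lipschitz $u\in L^1(q)$. This is Cheeger's inequality for log-concave measures [16].
* **(L2)** If $q'$ is a log-concave density and $\|q-q'\|_1$ is small enough, then $\|\operatorname{Cov}q-\operatorname{Cov}q'\|\le C\|q-q'\|_1^{1/2}$. Indeed, both densities put mass at least $3/4$ in a fixed ball. Borell's lemma bounds their fourth moments, and Cauchy–Schwarz applies.
* **(L3)** If $\chi$ is a log-concave density with $\operatorname{Cov}\chi\ge I/2$, then
$$\|\chi(\cdot-a)-\chi\|_1\le C\min(1,|a|)\le C'\|q(\cdot-a)-q\|_1.$$
For the first inequality, reduce to isotropic $\chi$. It is unimodal on lines and bounded by $Ce^{-c|x|}$, so its variation in each direction is bounded. For the second, choose an integer $N\le C/\min(1,|a|)$ with $\|q(\cdot-Na)-q\|_1\ge1$, and use the triangle inequality.

### 4.2. Marginals and fibres

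Fix an independent subspace $F$, and let $J=\{i:F\subset E_i\}$. For $i\notin J$ we have $E_i\perp F$, so $\sum_{i\in J}c_i=1$. If $x\in E_i$ for all $i\in J$, the identity $|x|^2=\sum c_i|P_ix|^2$ forces $P_ix=0$ for $i\notin J$, and so $x\in F$. Thus

$$\bigcap_{i\in J}(E_i\cap F^\perp)=\{0\}.\tag{5}$$

The datum restricts to a Prékopa–Leindler datum on $F$ and to a geometric datum on $F^\perp$. Write points as $(y,z)\in F\oplus F^\perp$. Let $p_i(y)$ and $m_i(z)$ be the marginals of $f_i$, and let $f_i^z=f_i(\cdot,z)/m_i(z)$. Whenever all $m_i(z_i)>0$, the definition of $S$ gives

$$\int_FSf(y,\bar z)\,dy\ \ge\ \exp\big(\delta((f_i^{z_i})_{i\in J})\big)\prod_im_i(z_i)^{c_i}.\tag{6}$$

Hence $\delta(m)\le\delta(f)$, and in the same way $\delta(p)\le\delta(f)$. If $(Z_i)$ is the Barthe coupling of $m$, then (4), (6) and Jensen's inequality give

$$\mathbb E\,\delta\big((f_i^{Z_i})_{i\in J}\big)\le\delta(f).\tag{7}$$

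For densities on $F$ put $d(\varphi,\varphi')=\inf_a\|\varphi-\varphi'(\cdot-a)\|_1$, and let $\mathcal L$ be the set of log-concave densities. If $|J|\ge2$, every tuple $\varphi=(\varphi_i)_{i\in J}$ satisfies

$$d(\varphi_i,\varphi_j)+d(\varphi_i,\mathcal L)\le C\sqrt{\delta(\varphi)}\qquad(i,j\in J).\tag{8}$$

To see this, take $i\ne j$, and let $h$ be the sup-convolution of $\varphi_i,\varphi_j$ with weights proportional to $c_i,c_j$. The Prékopa–Leindler inequality for $h$ and the remaining functions gives $(\int h)^{c_i+c_j}\le e^{\delta(\varphi)}$. Now apply (PL).

**Proposition 9.** *Suppose $|J|\ge2$ and $\delta(f)\le\varepsilon^2$, where $\varepsilon>0$. There are $\psi\in\mathcal L$ and $a_i\in F$ such that*

$$\|f_i-\psi(\cdot-a_i)\otimes m_i\|_1\le C\varepsilon\qquad(i\in J).$$

*Proof.* We may assume that $\varepsilon$ is small. Apply (8) to $p$. Using the symmetries of Section 2, we may assume that

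$$\|p_i-\psi\|_1\le C\varepsilon\qquad(i\in J),\tag{9}$$

where $\psi\in\mathcal L$ is centred and has covariance $I$.

*Step 1: the fibres are close to translates of one density.* Let $(Z_i)$ be the Barthe coupling of $m$. By (7) and (8),

$$\mathbb E\,d(f_i^{Z_i},f_j^{Z_j})^2+\mathbb E\,d(f_i^{Z_i},\mathcal L)^2\le C\varepsilon^2\qquad(i,j\in J).$$

Each $Z_i$ is a function of the projection of one Gaussian vector onto $E_i\cap F^\perp$. By (5), Lemma 8 applies. It gives $\mathbb E\,d(f_i^{Z_i},f_i^{Z_i'})\le C\varepsilon$ for an independent copy $Z_i'$ of $Z_i$. Fixing a suitable value of $Z_i'$, we find $\chi_i\in\mathcal L$ with

$$\int d(f_i^z,\chi_i)\,m_i(z)\,dz\le C\varepsilon.\tag{10}$$

*Step 2: the smoothed fibres are close to one density, without translation.* Let $\zeta$ be the density on $F$ proportional to $e^{-\sqrt{1+|y|^2}}$. It is log-concave, $|\nabla\log\zeta|\le1$, and $\log\zeta+|y|^2/2$ is convex. Put $q=\psi*\zeta$. We claim that

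$$\int\|f_i^z*\zeta-q\|_1\,m_i(z)\,dz\le C\varepsilon\qquad(i\in J).\tag{11}$$

For $i\in J$, let $\tilde f_i$ be the convolution of $f_i$ with $\zeta$ in the variable $y$. For $i\notin J$, let $\tilde f_i=f_i$. Apply the Prékopa–Leindler inequality to the functions $w\mapsto f_i(y_i-w,z_i)\zeta(w)$, $i\in J$. Since $\zeta$ is log-concave, it shows that $S\tilde f$ is at most the convolution of $Sf$ with $\zeta$ in $y$. Thus $\delta(\tilde f)\le\varepsilon^2$.

We now transport in the opposite order to Step 1. Let $U=(U_i)$ be the Barthe coupling of the $y$-marginals $\tilde p_i$ of $\tilde f_i$. Given $U$, let $(V_i)$ be the Barthe coupling of the densities $\tilde f_i(U_i,\cdot)/\tilde p_i(U_i)$, driven by an independent Gaussian vector $G$ in $F^\perp$. Then $X_i=(U_i,V_i)$ has density $\tilde f_i$. Applying (4) first conditionally on $U$ and then to $U$, we get

$$\mathbb E\,\frac{S\tilde f(\bar X)}{\prod_i\tilde f_i(X_i)^{c_i}}\le e^{\varepsilon^2}.\tag{12}$$

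For $i\in J$ let $\rho_i=\nabla_y\log\tilde f_i(X_i)$, and let $\bar\rho=\sum_{i\in J}c_i\rho_i$. Mixtures of log-convex functions are log-convex, so $\log\tilde f_i(y,V_i)+|y|^2/2$ is convex in $y$. Therefore, for all $w\in F$,

$$\log\tilde f_i(U_i+w,V_i)\ge\log\tilde f_i(X_i)+\langle\rho_i,w\rangle-|w|^2/2 .$$

The shifts $w_i=\rho_i-\bar\rho$, $i\in J$, leave $\bar X$ unchanged. So the ratio in (12) is at least $\exp(\frac12\sum_Jc_i|\rho_i-\bar\rho|^2)$, and Jensen's inequality gives

$$\mathbb E\sum_{i\in J}c_i|\rho_i-\bar\rho|^2\le2\varepsilon^2.$$

Given $U$, the vector $\rho_i$ is a function of $P_iG$, and $\mathbb E[\rho_i\mid U]=\nabla\log\tilde p_i(U_i)$. Applying Lemma 8 conditionally on $U$, we obtain

$$\mathbb E|\rho_i-\nabla\log\tilde p_i(U_i)|\le C\varepsilon .$$

Next, $\tilde p_i=p_i*\zeta$, $\|\nabla\zeta\|_1\le1$ and $|\nabla\log q|\le1$. Hence

$$\int|\nabla\log\tilde p_i-\nabla\log q|\,\tilde p_i\le\|\nabla\tilde p_i-\nabla q\|_1+\|\tilde p_i-q\|_1\le2\|p_i-\psi\|_1 .$$

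By (9) and the last two displays,

$$C\varepsilon\ge\mathbb E|\rho_i-\nabla\log q(U_i)|=\int m_i(z)\int\Big|\nabla\frac{f_i^z*\zeta}{q}\Big|\,q\,dy\,dz .$$

The density $q$ is log-concave with covariance $I+\operatorname{Cov}\zeta$, so (L1) gives (11).

*Step 3: removing the translations.* Fix $i\in J$, write $\chi=\chi_i$, and put

$$e(z)=\varepsilon+d(f_i^z,\chi)+\|f_i^z*\zeta-q\|_1 .$$

By (10) and (11), $\int e\,m_i\le C\varepsilon$. For each $z$ with $m_i(z)>0$, choose $a(z)$ with $\|f_i^z-\chi(\cdot-a(z))\|_1\le e(z)$. Then

$$\|(\chi*\zeta)(\cdot-a(z))-q\|_1\le2e(z).\tag{13}$$

Choose $z_0$ with $e(z_0)\le C\varepsilon$, and translate $\chi$ so that $a(z_0)=0$. Then $\|\chi*\zeta-q\|_1\le C\varepsilon$. The covariances of these two log-concave densities differ by $\operatorname{Cov}\chi-I$. So (L2) gives $\operatorname{Cov}\chi\ge I/2$ when $\varepsilon$ is small.

By (13) and $e(z)\ge\varepsilon$, we also have $\|q(\cdot-a(z))-q\|_1\le Ce(z)$. Now (L3) gives $\|\chi(\cdot-a(z))-\chi\|_1\le Ce(z)$, and hence $\|f_i^z-\chi\|_1\le Ce(z)$. Integrating in $z$, we obtain $\|f_i-\chi\otimes m_i\|_1\le C\varepsilon$. In particular $\|p_i-\chi\|_1\le C\varepsilon$, so by (9) we may replace $\chi$ by $\psi$. ∎

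**Corollary 10.** *For every geometric datum, $\inf_{g\in\mathcal E}\sum_i\|f_i-g_i\|_1\le C\sqrt{\delta(f)}$.*

*Proof.* We use induction on the number of independent subspaces. If there are none, Theorem 3 applies; the case $\delta(f)\ge\kappa/16$ and the case of the zero space are trivial.

Otherwise choose an independent subspace $F$. The datum on $F^\perp$ has the remaining independent subspaces and the same $F_0$. Since $\delta(m)\le\delta(f)$, the induction hypothesis approximates $m$ by a tuple $g'$ in the class $\mathcal E$ of that datum. For $i\notin J$ take $g_i=g_i'$. If $|J|\ge2$, take $g_i=\psi(\cdot-a_i)\otimes g_i'$ for $i\in J$, with $\psi$ and $a_i$ from Proposition 9. If $J=\{i\}$, then $E_i=F$ by (5), and we take $g_i=f_i$. In both cases $g\in\mathcal E$ and the required bound holds. ∎

## 5. Proof of Theorem 2

We work in the forward-reverse setting [10]. Let $L_j:\bigoplus_i\mathbb R^{n_i}\to\mathbb R^{n_j'}$ be linear surjections and $d_j>0$, for $j=1,\dots,m$. Let $D>0$ be the best constant in the implication

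$$\prod_if_i(x_i)^{c_i}\le\prod_jh_j(L_jx)^{d_j}\ \ \forall x\quad\Longrightarrow\quad D\prod_i\Big(\int f_i\Big)^{c_i}\le\prod_j\Big(\int h_j\Big)^{d_j}.\tag{14}$$

Inequality (1) is the case $m=d_1=1$, $L_1x=\sum c_iB_i^*x_i$.

We allow $h_j=\infty$ on a null set, and we read a product with an infinite factor as $\infty$. This does not change $D$. Indeed, one can truncate the $f_i$ to be bounded with compact support, add a small Gaussian to each $h_j$, and replace $\infty$ by a large constant.

After normalization, an extremizer is a family of probability densities $(f,h)$ with

$$\prod_if_i(x_i)^{c_i}\le D\prod_jh_j(L_jx)^{d_j}\quad\text{for all }x.\tag{15}$$

Call such a family *extremal*. Since $D>0$, scaling forces $\sum c_in_i=\sum d_jn_j'$. So extremal families are preserved by common dilations, as well as by translations of $x$.

We follow the scheme of convolutions, products and the central limit theorem that is used for the forward inequality in [5]. The following lemma makes products available in our setting without any regularity assumption.

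**Lemma 11.** *Let $(f,h)$ be extremal, and let $N_i$ and $N_j'$ be null sets. There is a point $x$, with all $x_i\notin N_i$ and all $L_jx\notin N_j'$, at which the two sides of (15) are equal, positive and finite.*

*Proof.* Let $0<\varepsilon<1/(k+m)$. By Lusin's theorem there are compact sets

$$A_i\subset\{f_i>0\}\setminus N_i,\qquad A_j'\subset\{0<h_j<\infty\}\setminus N_j'$$

on which the respective densities are continuous and have mass at least $1-\varepsilon$. Suppose that (15) is strict throughout the compact set $A=\{x:x_i\in A_i,\ L_jx\in A_j'\text{ for all }i,j\}$. Then, for small $\tau>0$, it holds on $A$ with $De^{-\tau}$ in place of $D$.

Multiply $f_i$ by $e^{-\tau/c_i}$ outside $A_i$, and multiply $h_j$ by $e^{\tau/d_j}$ outside $A_j'$. The new functions satisfy (15) everywhere with the constant $De^{-\tau}$. By (14),

$$\tau+\sum_ic_i\log\big(1-\varepsilon(1-e^{-\tau/c_i})\big)\le\sum_jd_j\log\big(1+\varepsilon(e^{\tau/d_j}-1)\big).$$

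Dividing by $\tau$ and letting $\tau\to0$ gives $1\le(k+m)\varepsilon$, a contradiction. ∎

**Convolutions and products.** Let $(f,h)$ and $(f',h')$ be extremal. For each $x$, the functions

$$f_i(\cdot)\,f_i'(x_i-\cdot),\qquad h_j(\cdot)\,h_j'(L_jx-\cdot)\tag{16}$$

satisfy (15) with the constant $D^2$. Applying (14) to them shows that $(f*f',h*h')$ is extremal. Here we redefine $f_i*f_i'$ to be $0$ where it is infinite.

Apply Lemma 11 to this convolved family. At the resulting point $x$, the normalized functions (16) form an extremal family. Moreover, the $x_i$ and $L_jx$ can be made to avoid any prescribed null sets.

**Gaining moments.** For any density $\varphi$ and any $R>0$,

$$\int_1^2\int_{|a|\le R}\varphi(a-\lambda y)\,da\,d\lambda=\int\varphi(w)\,\big|\{\lambda\in[1,2]:|w+\lambda y|\le R\}\big|\,dw\le\min\Big(1,\frac{2R}{|y|}\Big).$$

So if $\varphi$ has a finite moment of order $r\ge0$, then $y\mapsto\varphi(y)\varphi(a-\lambda y)$ has a finite moment of order $r+1$ for almost every $(\lambda,a)$.

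Fix a $\lambda$ for which this holds for almost every $a$, for each of the $k+m$ densities in $(f,h)$. Let $(f',h')$ consist of the normalized dilates $f_i(\lambda\,\cdot)$ and $h_j(\lambda\,\cdot)$. Choose $x$ as above, avoiding the exceptional null sets. Then (16) gives an extremal family with one more finite moment than $(f,h)$. Doing this twice, we obtain an extremal family with finite second moments.

**The Gaussian limit.** Translate so that all $f_i$ are centred. The $N$-fold convolution powers, rescaled by $\sqrt N$, form extremal families. By the central limit theorem in total variation [3, 21], the rescaled powers of a centred density with finite second moments converge in $L^1$ to a Gaussian density. If some $h_j$ is not centred, its rescaled powers tend to $0$ in $L^1_{loc}$.

Pass to a subsequence converging almost everywhere. Since the $L_j$ are surjective, the limits satisfy (15) for almost every $x$. The left side is positive, so none of the limits on the right is $0$. All the limits are therefore Gaussian densities, and (15) holds everywhere by continuity. This is a Gaussian extremizer.

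**Reduction to a geometric datum.** This step is standard [5, 18]. For Gaussian densities with covariances $\Sigma_i$,

$$\Big(\int Sf\Big)^2=\frac{\det M}{\prod_i(\det\Sigma_i)^{c_i}},\qquad M=\sum c_iB_i^*\Sigma_iB_i.\tag{17}$$

At a minimum, differentiation gives $B_iM^{-1}B_i^*=\Sigma_i^{-1}$. So the maps $V_i=M^{-1/2}B_i^*\Sigma_i^{1/2}$ are isometric embeddings with $\sum c_iV_iV_i^*=I$. They define a geometric datum obtained from the original one by linear changes of variables. ∎

## 6. Proof of Theorem 1

Linear changes of variables preserve deficits and $L^1$ distances between densities. By Theorem 2 we may therefore assume that the datum is geometric. The bound on $\sum\|f_i-g_i\|_1$ with $g\in\mathcal E$ follows from Corollary 10 when $\delta(f)>0$, and from [9] when $\delta(f)=0$.

As in [14], apply (1) to the functions $\min(f_i,g_i)$. This gives

$$\int\min(Sf,Sg)\ge\prod_i\big(1-\tfrac12\|f_i-g_i\|_1\big)^{c_i}\ge1-C\sqrt{\delta(f)}.$$

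Since $\int Sf=e^{\delta(f)}$ and $\int Sg=1$, the bound on $\|Sf-Sg\|_1$ follows.

It remains to prove optimality. All $c_i\le1$. If all $c_i=1$, the $E_i$ are pairwise orthogonal, and (1) is an identity by Fubini's theorem. Otherwise, say $c_1<1$. Take $f_1=N(0,(1+t)I)$ and $f_i=N(0,I)$ for $i\ne1$. By (17),

$$\delta(f)=\tfrac12\dim E_1\,\big(\log(1+c_1t)-c_1\log(1+t)\big)=O(t^2).$$

Suppose that the distance from $f$ to $\mathcal E$ is $o(t)$ along a sequence $t\downarrow0$. We use the standard fact that, near $\gamma$, the $L^1$ distance between two Gaussians is at least a constant times the distance between their covariances.

If $E_1$ contains an independent subspace $F$, then so does another $E_i$, because $c_1<1$. The $F$-marginals of $g_1$ and $g_i$ are translates of each other for every $g\in\mathcal E$. But those of $f_1$ and $f_i$ are at distance at least $ct$ modulo translations, which is a contradiction.

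Otherwise $E_1\subset F_0$. Comparing the marginals on $F_0$, we get $\Sigma P_1=(1+t)P_1+o(t)$ and $\Sigma P_i=P_i+o(t)$ on $F_0$ for $i\ne1$. Summing with the weights $c_i$ gives $\Sigma=I+c_1tP_1+o(t)$ on $F_0$. Restricting to $E_1$ gives $c_1t=t+o(t)$, again a contradiction.

So the distance from $f$ to $\mathcal E$ is at least $ct$ while $\delta(f)=O(t^2)$. Hence the exponent $1/2$ is optimal. ∎
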